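# Cube root bounds for the KPZ equation with non-Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional KPZ equation at a fixed, arbitrary coupling. The driving noise is bounded and built from independent, overlapping time layers. Each layer is an arbitrary stationary field with finite range of dependence in space. We show that the roughness exponent is at most $1/2$ at every slope. On average over slopes, the fluctuation and wandering exponents are at most $1/3$ and $2/3$. For kick forcing these bounds hold at every slope, and the variance from Brownian initial data is $t^{2/3+o(1)}$, whatever the law of the kicks. The main tool is an inequality that replaces Gaussian integration by parts and uses only the independence of separated half-lines.

## 1 Introduction

Kardar, Parisi and Zhang [KPZ] predicted that a one-dimensional growing interface fluctuates on the scale $t^{1/3}$ and is correlated over distances $t^{2/3}$. The law of the noise should not matter, provided that its correlations have short range.

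Hairer and Shen [HS] established this insensitivity in the weakly asymmetric regime. They considered
$$\partial_t h=\partial_x^2h+\lambda(\partial_xh)^2+\zeta$$
with non-Gaussian noise of finite range. They showed that, as $\lambda\to0$ and on times of order $\lambda^{-4}$, the solution converges to that of the equation driven by white noise. Their result does not address fixed $\lambda$ and $t\to\infty$, which is the regime of the original prediction.

In that regime, the variance is known to be of order $t^{2/3}$ for white noise [BQS, GK] and for several non-integrable models [LNS, KSZ]. These proofs rely on an explicit invariant measure. Without one, the standard bound is $t/\log t$ [AZ]; see [BSS] for an improvement in rotationally invariant first passage percolation. According to [KSZ], preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang announce convergence to the directed landscape for planar first and last passage percolation, under model-specific assumptions on the weights. We know those preprints only through that account and do not use them.

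Here we prove the predicted upper bounds at fixed coupling for a class of noises with no Gaussian, Poisson or product structure in space. After rescaling time and height, $\lambda$ is absorbed into the noise, and we consider
$$\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+V,\qquad h(0,x)=\theta x,\qquad x\in\mathbb R. \tag{1.1}$$
Write $h_\theta$ for the Hopf–Cole solution, and fix integers $m,N\ge1$.

**Assumption 1.1.** The fields $\xi_k:\mathbb R^2\to\mathbb R^N$, $k\in\mathbb Z$, are i.i.d., jointly measurable and $C^1$ in $x$. Both $\xi_k$ and $\partial_x\xi_k$ are locally bounded, and $\xi_k(t,\cdot)=0$ for $t\notin[0,m]$. Moreover:

- the law of $\xi_0$ is invariant under the shifts $S_a\xi(t,x)=\xi(t,x+a)$;
- $\sup_t\mathbb E|\partial_x\xi_0(t,0)|<\infty$;
- for every $z$, the restrictions of $\xi_0$ to $\{x\le z\}$ and $\{x\ge z+m\}$ are independent.

**Assumption 1.2.** For some bounded $\Psi\in C^1(\mathbb R^N)$ with bounded gradient, one of the following holds.

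- *Continuous forcing:* $V(t,x)=\Psi\big(\sum_k\xi_k(t-k,x)\big)$.
- *Kick forcing:* $V(t,x)=\sum_{k\ge0}\delta(t-k)\,\Psi(\xi_k(0,x))$.

There is no smallness condition on $\Psi$. The first case contains bounded smooth functions of finitely many Poisson shot noise fields, as in the example of [HS]: sort the Poisson points into layers by their time coordinate. The second is the setting of the randomly kicked Burgers equation [BL, BK]. The layers need not be local functions of independent variables; finitely dependent processes that are not of this form exist [HL].

Let $X_t$ be the endpoint of the directed polymer associated with $h_\theta(t,0)$, defined in Section 2. Set
$$\ell_\theta(t)=\mathbb E|X_t-\mathbb EX_t|,$$
where $\mathbb E$ averages over both the noise and the path.

**Theorem 1.3.** *Let Assumptions 1.1 and 1.2 hold. For every compact interval $\Theta$ and every $\varepsilon>0$ there is a constant $C$ such that, for all $t\ge2$,*
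$$\operatorname{Var}\big(h_\theta(t,x)-h_\theta(t,y)\big)\le Ct^\varepsilon|x-y|\qquad(\theta\in\Theta,\ x,y\in\mathbb R), \tag{1.2}$$
$$\int_\Theta\big(\operatorname{Var}h_\theta(t,0)+\ell_\theta(t)\big)\,d\theta\le Ct^{2/3+\varepsilon}. \tag{1.3}$$
*For kick forcing, $\operatorname{Var}h_\theta(t,0)+\ell_\theta(t)\le Ct^{2/3+\varepsilon}$ for every $\theta\in\mathbb R$.*

By the Borel–Cantelli lemma, (1.3) gives the corresponding bound at almost every slope along $t=2^j$.

**Corollary 1.4.** *Consider kick forcing, and let $h(0,\cdot)$ be an independent two-sided Brownian motion. For every $\varepsilon>0$ there are $c,C>0$ such that*
$$ct^{2/3}\le\operatorname{Var}h(t,0)\le Ct^{2/3+\varepsilon}\qquad(t\ge2).$$

**Remark 1.5.** These results fall short of full universality in three ways. We do not identify a limit law, we lose a factor $t^\varepsilon$, and we need bounded noise with a layer structure in time, which [HS] does not.

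The lower bound in Corollary 1.4 comes from the initial data. For linear data, no lower bound can hold at every slope in this generality. Indeed, let $g$ be a sum of smooth layers with bounded derivatives and take $V=\partial_tg-\frac12\partial_x^2g-\frac12(\partial_xg)^2$. Then the comparison principle shows that $h_0$ stays bounded.

**Remark 1.6.** The closest earlier argument is that of Gu and Quastel [GQ]. They integrate by parts in Gaussian noise and obtain an antisymmetric functional of two polymers. They then observe that it contributes nothing after the polymers first meet, and deduce the invariance of Brownian motion for the white noise equation. We borrow this cancellation.

Recovering the variance from the spatial covariance, and closing the estimate by convexity in $\theta$, follow [BQS, GK]. The new ingredients are Proposition 5.1, which replaces the integration by parts, and the path estimates of Section 3.

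*Proof of Theorem 1.3.* Bounded times are trivial, so let $t$ be large. Corollary 4.2 below gives (1.2), together with
$$\operatorname{Var}h_\theta(t,0)\le Ct^\varepsilon(1+\ell_\theta(t))\qquad(\theta\in\Theta). \tag{1.4}$$

Suppose that, for some $\beta\in[0,2]$, we have $\int_\Theta\operatorname{Var}h_\theta\,d\theta\le C_\Theta t^\beta$ for every compact $\Theta$. This holds for $\beta=2$ because the noise is bounded. Proposition 6.1 with $\delta=t^{(\beta-2)/4}$ then yields
$$\int_\Theta\ell_\theta\,d\theta\le Ct^{1/2+\beta/4}.$$
By (1.4), we may replace $\beta$ by $\frac12+\frac\beta4+\varepsilon$. The iterates of this map converge to $\frac23+\frac43\varepsilon$. Since $\varepsilon$ is arbitrary, finitely many steps prove (1.3).

For kick forcing, Lemma 2.2 shows that the integrand in (1.3) does not depend on $\theta$. ∎

### Structure of the article

Section 2 introduces the polymer measure. Section 3 bounds the speed of a polymer and shows that two nearby polymers have a good chance of meeting. Section 4 uses these estimates to bound the derivative of the covariance of $h$. The general inequality needed there is proved in Section 5. Section 6 contains the convexity argument and the proof of Corollary 1.4.

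## 2 Framework

Fix $t$, and let $s\in[0,t]$ denote time measured backwards from $t$. For an interval $I\subset[0,t]$ and a path $\gamma$, put
$$A_I(\gamma)=\int_IV(t-s,\gamma_s)\,ds.$$
For kicks, this is the sum over the integers $k\in[0,t)$ with $t-k\in I$. We choose $B$ so that $|A_I|\le B\max(|I|,1)$.

The Feynman–Kac formula reads
$$h_\theta(t,x)=\log\int e^{A_{[0,t]}(\gamma)+\theta\gamma_t}\,\mathcal W_x(d\gamma),$$
where $\mathcal W_x$ is Wiener measure started at $x$. The *polymer measure* from $x$ is obtained by normalising the integrand. We write $\mathbf P,\mathbf E$ for polymer probabilities and expectations given the noise, and $\mathbb P,\mathbb E$ when the noise is averaged too. Constants may depend on the law of the noise and on a compact interval $\Theta$ containing $\theta$.

We use two elementary facts throughout.

1. The polymer measure has density at most $e^{2Bt}$ with respect to Brownian motion with drift $\theta$.
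2. Given the path outside an interval $I$ with $|I|\ge1$, the path inside is a Brownian bridge reweighted by $e^{A_I}$. The normalised weight lies between $e^{-2B|I|}$ and $e^{2B|I|}$.

Let $X,Y$ be polymers from $0$ and $z>0$, independent given the noise. Set
$$Z=Y-X,\qquad\tau=\inf\{s:Z_s=0\}.$$

**Lemma 2.1.** *Exchanging the parts of $X$ and $Y$ after $\tau$ preserves their joint law. This remains true if the potential is deleted on a deterministic time interval. In particular, $\mathbf P(\tau\le t)\le2\mathbf P(Z_t\le0)$.*

*Proof.* The exchange preserves $\mathcal W_0\otimes\mathcal W_z$ by the strong Markov property, and it leaves the product of the two weights unchanged. On $\{\tau\le t\}$ it reverses the sign of $Z_t$. ∎

**Lemma 2.2.** *For kick forcing, $h_\theta(t,0)-\theta^2t/2$ has the law of $h_0(t,0)$. The law of $X_t-\theta t$ under $\mathbb P$ does not depend on $\theta$.*

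*Proof.* The Cameron–Martin substitution $\gamma_s\mapsto\gamma_s+\theta s$ removes the factor $e^{\theta\gamma_t}$ and shifts the $k$th kick by $\theta(t-k)$. The kicks are independent and stationary, so their joint law is unchanged. ∎

## 3 A priori bounds on the paths

Within one layer, two fast paths can visit the same place at different times. We therefore need to control their speed. A bounded potential can accelerate optimal paths to speeds of order $\log t$ [KKS], so the second assertion below has to use the randomness.

**Lemma 3.1.** *Outside an event of $\mathbb P$-probability at most $Ct^{-10}$, the oscillation of $X$ on every subinterval of $[0,t]$ of length one is at most $C\log t$. For continuous forcing, this bound can be replaced by $\eta\log t$, for any fixed $\eta>0$ and all large $t$.*

*Proof.* Subdivide $[0,t]$ dyadically, down to intervals with length in $[1,2)$. Let $v(J)$ be the mean velocity of $X$ on a dyadic interval $J$.

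If $J'$ is a half of $J$, then under a Brownian bridge $v(J')-v(J)$ is centred Gaussian with variance $1/|J|$. Hence
$$\mathbf P\big(|v(J')-v(J)|>u\big)\le2\exp\big(2B|J|-u^2|J|/2\big).$$
A union bound shows that, outside an event of the required probability, all dyadic intervals satisfy
$$|v(J')-v(J)|\le2\sqrt B+C\sqrt{\log t/|J|}. \tag{3.1}$$
In the same way, $|v([0,t])|\le C$, and on the finest intervals $X$ stays within $C\sqrt{\log t}$ of its linear interpolation. Summing (3.1) over the levels proves the first assertion.

Now consider continuous forcing and fix $\kappa\in(0,1)$. We claim that there is a $\Lambda$ such that, outside an event of probability at most $Ct^{-10}$,
$$|J|\ge t^\kappa\ \text{ and }\ |v(J)|\ge\Lambda\quad\Longrightarrow\quad|v(J')-v(J)|\le\kappa. \tag{3.2}$$

Assume this for the moment. On the levels with $|J|\ge t^\kappa$, each step takes $|v|$ to at most $\max(\Lambda+C,|v|+\kappa)$. There are at most $\kappa\log_2t+1$ further levels, on which we use (3.1). The final velocities are thus bounded by
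$$\Lambda+C\kappa\log t+C\sqrt{\log t},$$
with $C$ independent of $\kappa$. Taking $\kappa$ small gives the second assertion.

To prove (3.2), write $T=|J|$ and $\tilde V=V-\mathbb EV$. The function $\mathbb EV$ depends only on time. Set
$$Q(y,y')=E_{y,y'}\exp\Big(2\Big|\int_J\tilde V(t-s,\gamma_s)\,ds\Big|\Big),$$
where $E_{y,y'}$ refers to the Brownian bridge on $J$ from $y$ to $y'$. By the Cauchy–Schwarz and Jensen inequalities,
$$\mathbf P\big(|v(J')-v(J)|>\kappa\ \big|\ \text{endpoints }y,y'\big)\le2\,Q(y,y')\,e^{-\kappa^2T/4}. \tag{3.3}$$

Suppose that $|y'-y|\ge\Lambda T$. For a fixed path $\gamma$, split the integral of $\tilde V$ at integer values of $t-s$ into pieces $U_i$. These are bounded and centred. Pieces whose indices are congruent modulo $m+1$ are independent. Hölder's inequality therefore gives
$$\mathbb Ee^{2|\sum_iU_i|}\le2\exp\Big(C\sum_i\mathbb EU_i^2\Big).$$

Let $o_i$ be the oscillation, on the $i$th piece, of $\gamma$ minus its linear interpolation on $J$. Values of $\tilde V$ at spatial distance at least $m$ are independent. For each $s$, the set of $s'$ in the same piece with $|\gamma_s-\gamma_{s'}|<m$ has measure at most $2(m+o_i)/\Lambda$. Thus
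$$\mathbb EU_i^2\le C(m+o_i)/\Lambda.$$

Represent the centred bridge as $\beta_s-(s/T)\beta_T$, with $\beta$ a Brownian motion. Then $\sum_io_i$ is at most twice the sum of the oscillations of $\beta$ over the pieces, and those oscillations are independent. For $\Lambda$ large, it follows that
$$\mathbb EQ(y,y')\le2e^{CT/\Lambda}\le2e^{\kappa^2T/16}.$$

Consequently, the set of $(y,y')\in[-t^2,t^2]^2$ with $|y'-y|\ge\Lambda T$ and $Q(y,y')>e^{\kappa^2T/8}$ has expected area at most $8t^4e^{-\kappa^2T/16}$.

Under $\mathbf P$, the positions of $X$ at the two ends of $J$ have a joint density bounded by a deterministic constant. To see this, resample the path within unit time of each end. If $J$ starts at $0$, only the second position is random, and we use length instead of area. Also, $X$ leaves $[-t^2,t^2]$ with probability at most $e^{-t}$.

Since $T\ge t^\kappa$, (3.3) and a union bound over $J$ now prove (3.2). ∎

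**Lemma 3.2.** *Let $1\le d\le\log t$ and $s\in[d,t-d]$. For every realisation of the noise,*
$$\mathbf P(\tau>s,\ Z_s\le d)\le e^{C\sqrt{d\log t}}\,\mathbf P(s-d<\tau\le s)+t^{-10}.$$

*Proof.* Condition on both paths outside $(s-d,s+d)$. This determines the event $\{\tau>s-d\}$ and the number $\bar z=(Z_{s-d}+Z_{s+d})/2$. The conditional law of $Z_s$ has density between $e^{-8Bd}$ and $e^{8Bd}$ with respect to $\mathcal N(\bar z,d)$.

Put $K=d+C_1\sqrt{d\log t}$, where $C_1^2=20+16B$. If $\bar z>K$, the conditional probability of $\{Z_s\le d\}$ is at most
$$e^{8Bd-(K-d)^2/(2d)}\le t^{-10}.$$

Suppose instead that $\bar z\le K$. The standard normal distribution function $\Phi$ satisfies $(\log\Phi)'(u)\le1+\max(-u,0)$. Hence
$$\frac{\Phi((d-\bar z)/\sqrt d)}{\Phi(-\bar z/\sqrt d)}\le e^{K+\sqrt d}.$$
The conditional probability of $\{Z_s\le d\}$ is therefore at most $e^{16Bd+K+\sqrt d}$ times that of $\{Z_s\le0\}$. Finally, $\tau>s-d$ and $Z_s\le0$ together imply $s-d<\tau\le s$. ∎

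## 4 Bounds on the covariance

The field $H(x)=h_\theta(t,x)-\theta x$ is stationary and satisfies $|H-\theta^2t/2|\le Bt$. Set
$$R(z)=\operatorname{Cov}(H(0),H(z)).$$

**Theorem 4.1.** *For every $\varepsilon>0$ and all large $t$, the function $R$ is absolutely continuous and, for almost every $z>0$,*
$$|R'(z)|\le Ct^\varepsilon\Big(\mathbf 1_{z\le t^\varepsilon}+\mathbb P(Z_t\le t^\varepsilon)\Big)+Ct^{-5}.$$

*Proof.* **Step 1: one layer at a time.** The layer $\xi_k$ acts only at backward times in the set
$$I_k=[t-k-m,t-k]\cap[0,t].$$
For kicks, take $I_k=\{t-k\}$ instead. Only $O(t)$ layers act at all. Write $s_k=\min I_k$.

Moving the starting point by $a$ has the same effect on $H$ as shifting every layer by $a$. Thus $H'=\sum_kD_k$, where $D_k$ is the derivative of $H$ when only $\xi_k$ is shifted. For continuous forcing,
$$D_k(0)=\mathbf E\int_{I_k}\nabla\Psi\cdot\partial_x\xi_k(t-s-k,X_s)\,ds,$$
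with $\nabla\Psi$ evaluated at the sum of the layers at $(t-s,X_s)$. The formula for kicks is analogous.

These variables are integrable, by Assumption 1.1 and the bound on the density of the polymer measure. Fubini's theorem and stationarity show that $R$ is absolutely continuous, with
$$R'(z)=-\sum_k\mathbb E[H(z)D_k(0)]. \tag{4.1}$$

Fix $k$ and condition on all the other layers. Delete the potential on $I_k$. Let $\mu$ and $\nu$ be the laws of the resulting polymers from $0$ and $z$, restricted to $I_k$. These measures do not depend on $\xi_k$.

Put $w_\gamma=e^{A_{I_k}(\gamma)}$, and let $\dot w_\gamma$ be its derivative under shifts of $\xi_k$. Then
$$H(z)=\log\nu(w)+\text{const},\qquad D_k(0)=\frac{\mu(\dot w)}{\mu(w)}.$$
The second variable has conditional mean zero, by (5.2) below.

We may apply Proposition 5.1, with $b=Bm$ and a value of $L$ that does not depend on the other layers. Taking $\eta=t^{-10}$, it bounds the conditional expectation of $H(z)D_k(0)$ in absolute value by
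$$C(\log t)^3\,\mathfrak d(\mu,\nu)+Ct^{-10}, \tag{4.2}$$
where $\mathfrak d$ is defined in (5.1).

**Step 2: cancellation after the meeting time.** Split $\mu\otimes\nu$ according to whether the two polymers have met by time $s_k$. By Lemma 2.1, the part on which they have met is symmetric. Therefore $(\mu\otimes\nu-\nu\otimes\mu)_+$ is dominated by the part on which they have not met.

Restoring the potential on $I_k$ changes probabilities for the pair by a factor of at most $e^{4b}$. Hence $\mathfrak d(\mu,\nu)\le e^{4b}\,\mathbf P(E_k)$, where
$$E_k=\Big\{\tau>s_k,\ \ \min_{I_k}Y<\max_{I_k}X+m+1\Big\}.$$
Combining this with (4.1) and (4.2) gives
$$|R'(z)|\le C(\log t)^3\sum_k\mathbb P(E_k)+Ct^{-9}. \tag{4.3}$$

**Step 3: counting close encounters.** Let $d=\kappa\log t$, with $\kappa\in(0,1)$ to be chosen. Apply Lemma 3.1 to both paths. Outside an event of probability at most $Ct^{-10}$, each has oscillation at most $d/3$ on every $I_k$. For kicks this is automatic, because $I_k$ is a point. For large $t$, the event $E_k$ then implies
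$$\tau>s_k\quad\text{and}\quad Z_{s_k}\le d.$$

Consider first the indices with $s_k\in[d,t-d]$. Each time belongs to at most $Cd$ of the intervals $(s_k-d,s_k]$. By Lemmas 3.2 and 2.1, these indices contribute at most
$$Cd\,t^{C\sqrt\kappa}\,\mathbb P(Z_t\le0)+Ct^{-9}$$
to the sum in (4.3).

There are at most $Cd$ other indices, and for each of them $s_k$ is within $d$ of $0$ or of $t$. Outside the exceptional event, the first assertion of Lemma 3.1 shows that $Z_{s_k}\le d$ forces either $z\le C(\log t)^2$ or $Z_t\le C(\log t)^2$.

Choosing $\kappa$ so that $C\sqrt\kappa<\varepsilon/2$ completes the proof. ∎

**Corollary 4.2.** *The bounds (1.2) and (1.4) hold.*

*Proof.* Theorem 4.1 gives $|R'|\le Ct^\varepsilon$. The variance in (1.2) equals $2(R(0)-R(x-y))$, which proves that bound.

For (1.4), define $\tilde H(x)$ in the same way as $H(x)$, but using only the paths that stay within $t^2/4$ of $x$. The discarded paths have polymer probability at most $e^{2Bt-ct^3}$, so $|H-\tilde H|\le t^{-10}$ for large $t$. The variables $\tilde H(0)$ and $\tilde H(t^2)$ are independent. It follows that $|R(t^2)|\le Ct^{-9}$.

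By stationarity, $Y_t-z$ and $X_t$ have the same law under $\mathbb P$. Therefore
$$\int_0^\infty\mathbb P(Z_t\le t^\varepsilon)\,dz\le t^\varepsilon+2\int_0^\infty\mathbb P\big(|X_t-\mathbb EX_t|\ge u/2\big)\,du=t^\varepsilon+4\ell_\theta(t).$$
Integrating Theorem 4.1 over $[0,t^2]$ yields $R(0)\le Ct^{2\varepsilon}(1+\ell_\theta(t))$. ∎

## 5 A general inequality

Let $\xi$ be a field with shift-invariant law, whose restrictions to $\{x\le z\}$ and $\{x\ge z+m\}$ are independent for every $z$. Let $\Gamma$ be the space of continuous paths on a compact interval, which may be a point.

Suppose we are given jointly measurable functions $w_\gamma(\xi)$ and $\dot w_\gamma(\xi)$, for $\gamma\in\Gamma$, with the following properties:

- $e^{-b}\le w_\gamma\le e^b$ and $\mathbb E|\dot w_\gamma|\le L$;
- the map $a\mapsto w_\gamma(S_a\xi)$ is absolutely continuous, with derivative $\dot w_\gamma(S_a\xi)$;
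- both functions are determined by $\xi$ on $\{x\le\max\gamma\}$, and also by $\xi$ on $\{x\ge\min\gamma\}$.

For a finite measure $\rho$ on $\Gamma$, write $\rho(w)=\int w_\gamma\,\rho(d\gamma)$. For deterministic probability measures $\mu,\nu$ on $\Gamma$, define
$$\mathfrak d(\mu,\nu)=(\mu\otimes\nu-\nu\otimes\mu)_+\big\{(\gamma,\gamma'):\min\gamma'<\max\gamma+m+1\big\}. \tag{5.1}$$

**Proposition 5.1.** *There is a constant $C=C(b,L)$ such that, for all $\mu,\nu$ and all $\eta\in(0,\frac12]$,*
$$\Big|\mathbb E\Big[\log\nu(w)\,\frac{\mu(\dot w)}{\mu(w)}\Big]\Big|\le C|\log\eta|^3\,\mathfrak d(\mu,\nu)+C\eta.$$

The left side is the mean Lévy area per unit length of the stationary curve $a\mapsto(\log\mu(w),\log\nu(w))(S_a\xi)$. It vanishes when $\mu=\nu$, and when the two measures see independent parts of $\xi$. The proposition interpolates between these cases.

*Proof.* Let $\rho$ be a finite measure and $F$ a continuous function on the range of $\rho(w)$. Stationarity, applied to a primitive of $F$, gives
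$$\mathbb E\big[\rho(\dot w)\,F(\rho(w))\big]=0. \tag{5.2}$$

**Step 1: Laplace transform.** We use the identities
$$\frac1u=\int_0^\infty e^{-pu}\,dp,\qquad\log u=\int_0^\infty\big(e^{-q}-e^{-qu}\big)\frac{dq}q.$$
By (5.2), the term containing $e^{-q}$ has mean zero. The expectation to be bounded is therefore $-\int_0^\infty\!\int_0^\infty U(p,q)\,dp\,dq$, where
$$U(p,q)=\frac1q\,\mathbb E\big[\mu(\dot w)\,e^{-p\mu(w)-q\nu(w)}\big].$$
We have $|e^{-q}-e^{-q\nu(w)}|\le qe^be^{-qe^{-b}}$. This justifies the use of Fubini's theorem and shows that
$$|U(p,q)|\le Le^b\,e^{-e^{-b}(p+q)}. \tag{5.3}$$

It now suffices to prove
$$|U(p,q)|\le C(1+p+q)\,\mathfrak d(\mu,\nu). \tag{5.4}$$
Indeed, the proposition follows by using (5.4) for $p+q\le2e^b|\log\eta|$ and (5.3) elsewhere.

**Step 2: cutting the paths into two families.** Put $\rho=p\mu+q\nu$. Let $\mathcal L$ be a measurable subset of $\Gamma$, let $\mathcal R$ be its complement, and set
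$$\mathcal N=\{(\gamma,\gamma'):\min\gamma'<\max\gamma+m+1\}.$$
We claim that
$$\big|\mathbb E\big[\rho(\dot w\mathbf 1_{\mathcal L})\,e^{-\rho(w)}\big]\big|\le C(1+p+q)\,(\rho\otimes\rho)\big((\mathcal L\times\mathcal R)\cap\mathcal N\big). \tag{5.5}$$

For $i,j\in\mathbb Z$, define
$$\mathcal L_i=\mathcal L\cap\{\max\gamma\le i\},\qquad\mathcal R_j=\mathcal R\cap\{\min\gamma\ge j\},$$
$$F_i=\rho(\dot w\mathbf 1_{\mathcal L_i})\,e^{-\rho(w\mathbf 1_{\mathcal L_i})},\qquad G_j=e^{-\rho(w\mathbf 1_{\mathcal R_j})}.$$
Each $F_i$ has mean zero by (5.2) and is determined by $\xi$ on $\{x\le i\}$. Each $G_j$ is determined by $\xi$ on $\{x\ge j\}$. Since $\rho$ has total mass $p+q$,
$$\mathbb E|F_i-F_{i-1}|\le L\big(1+e^b(p+q)\big)\,\rho(\mathcal L_i\setminus\mathcal L_{i-1}),$$
$$|G_j-G_{j+1}|\le e^b\,\rho(\mathcal R_j\setminus\mathcal R_{j+1}).$$

As $F_{-\infty}=0$, $G_{+\infty}=1$ and $\mathbb EF_{+\infty}=0$, the expectation in (5.5) equals the absolutely convergent sum
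$$\mathbb E\big[F_{+\infty}(G_{-\infty}-1)\big]=\sum_{i,j}\mathbb E\big[(F_i-F_{i-1})(G_j-G_{j+1})\big].$$
If $j\ge i+m$, the two factors are independent and the first is centred, so the term vanishes. For every other pair $(i,j)$,
$$(\mathcal L_i\setminus\mathcal L_{i-1})\times(\mathcal R_j\setminus\mathcal R_{j+1})\subset\mathcal N.$$
These product sets are disjoint, and (5.5) follows.

**Step 3: integrating over the cut.** Let $\varphi=d\mu/d\rho$ and $\psi=d\nu/d\rho$. We have
$$\mu(\dot w)=\int_0^\infty\rho(\dot w\mathbf 1_{\varphi>u})\,du.$$
Apply (5.5) with $\mathcal L=\{\varphi>u\}$ and integrate over $u$. This gives
$$q\,|U(p,q)|\le C(1+p+q)\int_{\mathcal N}\big(\varphi(\gamma)-\varphi(\gamma')\big)_+\,\rho(d\gamma)\,\rho(d\gamma').$$
Because $p\varphi+q\psi=1$,
$$\varphi(\gamma)-\varphi(\gamma')=q\big(\varphi(\gamma)\psi(\gamma')-\psi(\gamma)\varphi(\gamma')\big).$$
The last integral therefore equals $q\,\mathfrak d(\mu,\nu)$, which proves (5.4). ∎

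## 6 Identification of the exponents

Write $h_\theta=h_\theta(t,0)$ and $\sigma_\theta^2=\operatorname{Var}h_\theta$. Let $\Theta'$ be the closed $1$-neighbourhood of $\Theta$.

**Proposition 6.1.** *For every $\delta\in(0,1]$,*
$$\int_\Theta\ell_\theta(t)\,d\theta\le C\sqrt t+C\delta t+\frac C\delta\Big(\int_{\Theta'}\sigma_\theta^2\,d\theta\Big)^{1/2}.$$

*Proof.* We have $\partial_\theta h_\theta=\mathbf EX_t$, and $\partial_\theta^2h_\theta$ is the variance of $X_t$ under $\mathbf P$. Thus $h_\theta$ is convex in $\theta$. Since $|h_\theta-\theta^2t/2|\le Bt$, it follows that $|\partial_\theta h_\theta|\le Ct$ on $\Theta'$. By the Cauchy–Schwarz inequality,
$$\int_\Theta\mathbb E|X_t-\mathbf EX_t|\,d\theta\le C\Big(\mathbb E\int_\Theta\partial_\theta^2h_\theta\,d\theta\Big)^{1/2}\le C\sqrt t.$$

The function $\bar x(\theta)=\mathbb EX_t=\partial_\theta\mathbb Eh_\theta$ is nondecreasing. By convexity,
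$$\mathbf EX_t\le\frac{h_{\theta+\delta}-h_\theta}\delta\le\bar x(\theta+\delta)+\frac{|h_{\theta+\delta}-\mathbb Eh_{\theta+\delta}|+|h_\theta-\mathbb Eh_\theta|}\delta.$$
The mean absolute value of a centred variable is twice the mean of its positive part. Hence
$$\mathbb E|\mathbf EX_t-\bar x(\theta)|\le2\big(\bar x(\theta+\delta)-\bar x(\theta)\big)+\frac2\delta(\sigma_{\theta+\delta}+\sigma_\theta).$$
The first term on the right integrates over $\Theta$ to at most $C\delta t$. The Cauchy–Schwarz inequality handles the second. ∎

*Proof of Corollary 1.4.* Let $W$ be the initial condition. Write $h^W$ for the resulting height at $(t,0)$, and $\sigma^2$ for its variance.

**Upper bound.** Put $\delta=t^{-1/3}$ and $M=\sup_y(W(y)-\delta|y|)$, so that $\mathbb EM^2\le C\delta^{-2}$. Jensen's inequality and the bound $e^{W(y)}\le e^M(e^{\delta y}+e^{-\delta y})$ give
$$h_0+\mathbf EW(X_t)\le h^W\le\max(h_\delta,h_{-\delta})+M+\log2.$$
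Here $X$ is the polymer for flat data, which is independent of $W$.

By Lemma 2.2, $\mathbb Eh_{\pm\delta}=\mathbb Eh_0+\delta^2t/2$ and $\mathbb EX_t=0$. In particular, $\mathbb E(\mathbf EW(X_t))^2\le\ell_0(t)$. Theorem 1.3 now yields $\mathbb E(h^W-\mathbb Eh_0)^2\le Ct^{2/3+\varepsilon}$.

**Lower bound.** We follow [BQS, GK]. Let $X$ now be the polymer with terminal weight $e^{W}$. Gaussian integration by parts in $W$ gives, for $r>0$,
$$r\,\mathbb P(X_t>r)\le\int_0^r\mathbb P(X_t>y)\,dy=\operatorname{Cov}(h^W,W(r))\le\sigma\sqrt r. \tag{6.1}$$

Suppose that $\sigma\le\kappa t^{1/3}$ with $\kappa\le1$, and put $\theta=Kt^{-1/3}$ with $K$ large. Let $g$ and $\tilde g$ be the heights at $(t,0)$ for the initial conditions
$$W(y)+\theta y\qquad\text{and}\qquad W(y)+\theta\min(y_+,2\theta t),$$
respectively. The substitution in Lemma 2.2 shows that $g=\theta^2t/2+W(\theta t)+h'$, where $h'$ has the law of $h^W$. It also shows that the endpoint of the polymer for $g$ has the law of $X_t+\theta t$. We obtain three estimates.

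1. By Chebyshev's inequality, $g\ge\mathbb Eh^W+\theta^2t/4+1$ except with probability $CK^{-3}$.
2. By (6.1), the polymer for $g$ gives mass at least $1/2$ to endpoints $y\le2\theta t$, except with probability $2\kappa/\sqrt K$. For such $y$, the second initial condition dominates the first. On this event, $\tilde g\ge g-\log2$.
3. By the Cameron–Martin, Cauchy–Schwarz and Chebyshev inequalities,
$$\mathbb P\big(\tilde g\ge\mathbb Eh^W+\theta^2t/4\big)\le e^{\theta^3t}\,\frac{4\sigma}{\theta^2t}\le4\kappa\,e^{K^3}K^{-2}.$$

These estimates are incompatible if we first take $K$ large and then $\kappa$ small. Hence $\sigma\ge ct^{1/3}$. ∎

**Remark 6.2.** The essential use of the layer structure is in (4.1), where it allows one time slab to be translated without changing the law of the noise. We do not know how to carry out this step for an arbitrary field with finite range of dependence in space-time.

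## References

[AZ] K. Alexander, N. Zygouras. Subgaussian concentration and rates of convergence in directed polymers. *Electron. J. Probab.* 18 (2013).

[BK] Y. Bakhtin, K. Khanin. On global solutions of the random Hamilton–Jacobi equations and the KPZ problem. *Nonlinearity* 31 (2018).

[BL] Y. Bakhtin, L. Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. *Comm. Pure Appl. Math.* 72 (2019).

[BQS] M. Balázs, J. Quastel, T. Seppäläinen. Fluctuation exponent of the KPZ/stochastic Burgers equation. *J. Amer. Math. Soc.* 24 (2011).

[BSS] R. Basu, V. Sidoravicius, A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

[GK] Y. Gu, T. Komorowski. Another look at the Balázs–Quastel–Seppäläinen theorem. arXiv:2203.03733.

[GQ] Y. Gu, J. Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465.

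[HL] A. Holroyd, T. Liggett. Finitely dependent coloring. *Forum Math. Pi* 4 (2016).

[HS] M. Hairer, H. Shen. A central limit theorem for the KPZ equation. arXiv:1507.01237.

[KKS] K. Khanin, D. Khmelev, A. Sobolevskii. On the velocities of Lagrangian minimizers. *Moscow Math. J.* 5 (2005).

[KPZ] M. Kardar, G. Parisi, Y.-C. Zhang. Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* 56 (1986).

[KSZ] B. Kołodziejek, E. Sorensen, X. Zeng. KPZ and Edwards–Wilkinson scale fluctuation bounds for a generalized class of lattice growth models. arXiv:2612.24334.

[LNS] B. Landon, C. Noack, P. Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. arXiv:2011.12812.
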